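\documentclass[11pt]{amsart}
\usepackage[a4paper,bottom=35mm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{theorem*}{Theorem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bd}{\partial}
\newcommand{\tri}{\mathcal{T}}
\newcommand{\ind}{\mathcal{I}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\hh}{\mathrm{H}}
\newcommand{\jtet}{J_{\Delta}}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tet}{Tet}

\title{Invariance of the $3$D index and Dehn filling of arbitrary cusps}
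\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that any two $1$-efficient ideal triangulations of an orientable $3$-manifold with torus cusps have the same $3$D index, for every boundary class. We use this to extend the Gang-Yonekura formula, which Celoria, Hodgson and Rubinstein proved for the replacement of one standard cusp by a layered solid torus. On every cusped hyperbolic manifold the formula holds for the simultaneous filling of any proper subset of the cusps, outside finitely many slopes on each, with arbitrary $1$-efficient triangulations before and after the filling. The proof of invariance realises symmetrised sums of indices as Euler characteristics of a chain complex of surfaces. This complex is defined for all triangulations, including those whose index diverges.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

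The $3$D index of Dimofte, Gaiotto and Gukov~\cite{DGG} assigns a $q$-series $\ind^\gamma_\tri$ to an ideal triangulation $\tri$ of a $3$-manifold $M$ with torus boundary and a class $\gamma\in\hh_1(\bd M;\Z)$. It converges exactly when $\tri$ is $1$-efficient~\cite{GHRS,GHHR}, and physics predicts that it depends only on $M$ and $\gamma$. The difficulty is that a sequence of Pachner moves between two $1$-efficient triangulations may pass through triangulations with no index at all. Independence of the triangulation was established for regular subdivisions of Epstein-Penner decompositions in~\cite{GHRS}, and for triangulations with strict angle structures in~\cite{GK}. The connectivity theorem for essential triangulations~\cite{KSS} and the recent existence theorem for geometric triangulations~\cite{Ge} do not compare arbitrary $1$-efficient ones.

The same difficulty affects Dehn filling. Gang and Yonekura~\cite{GY} proposed a formula for the index of a filled manifold. Celoria, Hodgson and Rubinstein~\cite[Thm.~6.2]{CHR} proved it when the cusp is \emph{standard}, that is, made of two tetrahedra, and the filled triangulation is obtained by replacing these with a layered solid torus. They deduced a topological statement for hyperbolic manifolds whose cusp satisfies a genericity condition~\cite[Cor.~6.6]{CHR}, and asked for extensions to non-standard cusps and to several cusps~\cite[Sec.~15, Question~2]{CHR}. We prove the following (see Theorem~\ref{thm:main}; the kernel $\mathcal K$ is given in~\eqref{eq:kernel}).

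\begin{theorem*}
Let $M$ be an orientable finite-volume hyperbolic $3$-manifold with cusps $T_1,\dots,T_r$, and let $1\le s<r$. There are finite sets $B_i$ of slopes on $T_i$ such that, if $\alpha_i\notin B_i$ for $i\le s$, then
\[
\ind^0_{\tri'}=\frac1{2^s}\sum_{\gamma_1,\dots,\gamma_s}\mathcal K_{\alpha_1}(\gamma_1)\cdots\mathcal K_{\alpha_s}(\gamma_s)\;\ind_\tri^{(\gamma_1,\dots,\gamma_s,0,\dots,0)}
\]
for every $1$-efficient triangulation $\tri$ of $M$ and every $1$-efficient triangulation $\tri'$ of $M(\alpha_1,\dots,\alpha_s)$.
\end{theorem*}

No cusp has to be standard or generic, and $\tri'$ need not be related to $\tri$. The main ingredient is a proof of the predicted invariance, with no hyperbolicity assumption (Theorem~\ref{thm:inv}).

\begin{theorem*}
Any two $1$-efficient ideal triangulations of $M$ have the same index $\ind^\gamma$, for every $\gamma\in\hh_1(\bd M;\Z)$.
\end{theorem*}

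We do not connect the two triangulations through $1$-efficient ones. Instead we attach to \emph{every} triangulation a chain complex, whose homology is unchanged by Pachner moves. Adding boundary-parallel tori makes this homology a module over a polynomial ring. For a $1$-efficient triangulation the module is finitely generated in each $q$-degree, and the alternating sums of its ranks determine the index.

Several ideas come from earlier work. The interpretation of the index as a limit of Turaev-Viro sums is due to Frohman and Kania-Bartoszynska~\cite{FKB} and to Garoufalidis and van der Veen~\cite{GV}. Our complex is a derived form of the Bar-Natan skein module~\cite{AF}, in the spirit of blob homology~\cite{MW}. Hogancamp, Rose and Wedrich~\cite{HRW} constructed the corresponding dg categories of surfaces, as part of a categorification of Turaev-Viro theory. They conjectured an extension to $3$-manifolds and proposed a derived Kirby colour for $2$-handles. We use their gluing by shuffle products and their category of the annulus. Lemma~\ref{lem:loop} is modelled on Rozansky's theorem on tails of Khovanov homology~\cite{Roz2}, where crossings are also used to approximate projectors.

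Fillings that produce closed manifolds are not covered; see Section~\ref{sec:questions}.

\section{Triangulations, normal surfaces and the 3D index}\label{sec:normal}

Throughout, $M$ is compact, connected and oriented, with boundary tori $T_1,\dots,T_r$, $r\ge1$, and $\tri$ is an ideal triangulation with edge set $\E$. We put $t=-q^{1/2}$, and \emph{degree} means degree in $t$. We write $(q)_n=\prod_{j=1}^n(1-q^j)$ and $[n]=(t^n-t^{-n})/(t-t^{-1})$. Multicurves in $\bd M$ have only essential components, and may be empty.

\subsection{Q-normal surfaces}

We recall some facts from~\cite[Secs.~6--8]{GHHR}; see also~\cite[Secs.~2, 5]{CHR}. The real solutions of the $Q$-matching equations are spanned by edge solutions $E_e$, tetrahedral solutions $T_\Delta$, and peripheral solutions $\Gamma_\xi$ of oriented normal multicurves $\xi$. The formal Euler characteristic and the boundary are the linear maps with
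\[
\chi(E_e)=-2,\quad\chi(T_\Delta)=-1,\quad\chi(\Gamma_\xi)=0,\qquad\bd E_e=\bd T_\Delta=0,\quad\bd\Gamma_\xi=2[\xi].
\]
Every integer solution with boundary $[\xi]$ is $\frac12\Gamma_\xi$ plus a combination of the $E_e$ and $T_\Delta$ with coefficients in $\frac12\Z$~\cite[Rmk.~7.6]{GHHR}.

A solution is \emph{minimal} if its coordinates in each tetrahedron are $(a_\Delta,b_\Delta,0)$ in some order, with $a_\Delta,b_\Delta\ge0$. A minimal integer solution with all $a_\Delta b_\Delta=0$ is an embedded normal surface, closed or spun, and $\chi$ is then its Euler characteristic. The triangulation is \emph{$1$-efficient} if the vertex links are its only closed connected embedded normal surfaces with $\chi\ge0$.

\begin{lem}\label{lem:growth}
Let $J$ be a set of cusps, possibly empty. Suppose that every embedded normal surface that contains a quad and spins only into cusps of $J$ has $\chi<0$. Then there is $\varepsilon>0$ such that for each $C$ there is $C'$ with
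\[
-\chi(S)+\sum_\Delta(a_\Delta-C)_+(b_\Delta-C)_+\ge\varepsilon\|S\|-C'
\]
for all minimal real solutions $S$ with boundary supported on $J$.
\end{lem}
\begin{proof}
Such solutions of $\ell^1$-norm one form a compact set. Those with all $a_\Delta b_\Delta=0$ form finitely many rational polytopes, on which $\chi<0$. Hence $-\chi\ge\varepsilon$ on a neighbourhood of these polytopes. Along the remaining rays the sum grows quadratically, uniformly in the ray.
\end{proof}

\subsection{The index}

By~\cite{GV}, the symmetric tetrahedral index is
\begin{equation}\label{eq:J}
\jtet(a,b,c)=(q)_\infty\sum_{n\ge-\min(a,b,c)}\frac{t^n\,q^{\delta(a+n,b+n,c+n)/2}}{(q)_{a+n}(q)_{b+n}(q)_{c+n}},\qquad\delta(a,b,c)=ab+bc+ca.
\end{equation}
For an integer solution $S$ put $I(S)=t^{-\chi(S)}\prod_\Delta\jtet(S|_\Delta)$. This depends only on $S$ modulo the group $\T$ generated by the $T_\Delta$. For minimal $S$ it has degree $-\chi(S)+\sum a_\Delta b_\Delta$. The \emph{$3$D index} of a $1$-efficient triangulation is
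\[
\ind_\tri^\gamma=\sum_{S\bmod\T,\ \bd S=\gamma}I(S).
\]

\subsection{Edge weights}\label{ssec:weights}

Given integers on the six edges of a tetrahedron, let $y$ be the largest of the three half-sums of opposite entries. Subtracting these half-sums from $y$ gives quad coordinates $(a,b,0)$. Put
\begin{equation}\label{eq:z}
z=\tfrac12(\text{sum of the six entries})-y.
\end{equation}
The entries are \emph{admissible} if on each face they have even sum and satisfy the triangle inequalities. They are then the edge weights of $a+b$ quads and $z-a-b$ triangles.

For $k\in\Z^\E$ write $|k|=\sum k_e$. The construction above gives a minimal real solution
\[
S_k=-\tfrac12\sum_ek_eE_e+\sum_\Delta y_\Delta T_\Delta,\qquad\bd S_k=0,\qquad\chi(S_k)=|k|-\sum_\Delta y_\Delta.
\]
Let $\nu_i\in\Z^\E$ be the weight vector of the link of $T_i$, and let $\Lambda\cong\Z^r$ be the lattice spanned by the $\nu_i$. If $k,k'$ have the same parities of face sums and $S_k=S_{k'}$, then $k-k'$ is the weight vector of an integer combination of matching triangles. Hence $k-k'\in\Lambda$.

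\section{1-efficiency and Dehn fillings}

We first show that efficient triangulations with standard cusps exist without any genericity assumption. The proof uses small horoballs as in~\cite{GS}, and angled blocks as in~\cite{FG}. Recall that a standard cusp is the cone on a two-triangle punctured torus. We write LST$(\alpha)$ for the layered solid torus with this boundary and meridian $\alpha$, as in~\cite[Sec.~2.3]{CHR}.

\begin{thm}\label{thm:efficient}
Let $M$ be hyperbolic and $1\le s<r$. There are a triangulation $\tri^*$ with standard cusps at $T_1,\dots,T_s$, whose other vertices lie at $T_{s+1},\dots,T_r$, and finite sets of slopes $B_1,\dots,B_s$, with the following properties.
\begin{enumerate}
\item Replacing any subset of these standard cusps by solid tori {\rm LST}$(\alpha_i)$, with $\alpha_i\notin B_i$, gives a $1$-efficient triangulation.
\item $\tri^*$ satisfies the hypothesis of Lemma~\ref{lem:growth} for $J=\{T_1,\dots,T_s\}$.
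\end{enumerate}
\end{thm}
\begin{proof}
\emph{Construction.} Take the Epstein-Penner decomposition~\cite{EP} with very small horoballs at $T_1,\dots,T_s$. Place one of these at $\infty$, at height $h$. The points equidistant from it and a horoball of diameter $D$ form a hemisphere of radius $\sqrt{Dh}$. For large $h$ only the hemispheres with maximal $D$ are visible from above, and these belong to $T_{s+1},\dots,T_r$. So the cells at $T_i$ are pyramids over the Delaunay polygons of a finite subset of a flat torus. Their union is a \emph{cusp block} $K_i$. Its boundary is a punctured torus, with positive exterior dihedral angle along each Delaunay edge.

Divide the other cells into geodesic ideal tetrahedra, and the Delaunay polygons into triangles. Where the two triangulations of a face disagree, insert a stack of flat tetrahedra, one for each flip. The dihedral angles around every edge sum to $2\pi$.

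Now retriangulate the inside of $K_i$. Perturb the vertices on the flat torus into general position, keeping the triangulation of $\bd K_i$ straight. Begin with a straight triangulation that uses only one vertex, and insert the others by $1$-$3$ moves. Then reach the triangulation of $\bd K_i$ by flips through straight triangulations. This is possible because each straight triangulation can be flipped to the Delaunay one~\cite{BS}. Start from a standard cusp and layer on one tetrahedron for each move. Doing this for every $i\le s$ defines $\tri^*$. We keep the original dihedral angles on $\bd K_i$, whether or not the cusp is filled.

The \emph{length} of a normal curve on $\bd K_i$ is the sum of the exterior angles it crosses. Lengths are positive, and only finitely many normal curves have length at most $2\pi$. An inessential normal curve has length at least $2\pi$, with equality only for a vertex link. This is Rivin's inequality for non-backtracking circuits on a convex ideal polyhedron~\cite{Riv}, applied to the convex hull of a large finite set of vertices of the lifted block. Let $B_i$ consist of the slopes of normal curves of length at most $2\pi$, the slopes of all loop edges in the triangulations just used, and the slopes with degenerate layered solid tori.

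\smallskip
\emph{Pieces in a cusp block.} Let $G$ be a connected embedded normal surface in $K_i$, filled or not. Suppose $G$ is closed, or is a disc with vertex-linking boundary. We claim that $G$ has no quads.

Pass inwards through the layers, assuming inductively that $G$ meets the current torus in at most one curve, which is a vertex link. In the tetrahedron of a $1$-$3$ move all six weights are then known, and they exclude quads. Consider the tetrahedron of a flip, with outer diagonal $01$ and inner diagonal $23$. The faces $012$ and $013$ contain equally many arcs around $0$, which excludes the two quad types that meet $01$. A quad of the third type would force $23$ to be a loop, and would split the curve into two curves parallel to that loop. These lie in the disc $G$, so the loop would be null-homotopic in the block. But it is essential in the torus and does not have slope $\alpha_i$. Finally, in a standard cusp the weights again exclude quads. This proves the claim.

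\smallskip
\emph{Areas.} Let $F$ be a connected embedded normal surface with $\chi(F)\ge0$, which is closed or spins only into unfilled cusps among $T_1,\dots,T_s$. We show that $F$ has no quads. By the claim we may assume that $F$ is not contained in a cusp block. Cut $F$ into its components $G$ in the cusp blocks and in the remaining tetrahedra. Let the area of $G$ be the sum of the exterior angles along $\bd G$, minus $2\pi\chi(G)$. The areas add up to $-2\pi\chi(F)$.

A triangle has area zero. The area of a quad is twice the dihedral angle of the edges it misses. By the choice of $B_i$, a piece in a cusp block has positive area unless it is a disc with vertex-linking boundary, which has area zero. Thus all areas vanish, and quads can occur only in flat tetrahedra. There the quad that misses both diagonals has positive area. The other two types are excluded as above, moving through each stack from a neighbouring cell. This proves (1) and (2).
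\end{proof}

\section{The Gang-Yonekura formula}

For a slope $\alpha$ on a torus $T$ and $\gamma\in\hh_1(T;\Z)$, let $|\gamma|$ be the number of components of $\gamma$, and put
\begin{equation}\label{eq:kernel}
\mathcal K_\alpha(\gamma)=(-1)^{|\gamma|}\begin{cases}q^{|\gamma|/2}+q^{-|\gamma|/2}&\text{if }\alpha\cdot\gamma=0,\\-1&\text{if }\alpha\cdot\gamma=\pm2,\\0&\text{otherwise.}\end{cases}
\end{equation}
We use the result of Celoria, Hodgson and Rubinstein in the form given by their gluing theorem and relative formula.

\begin{thm}[{\cite[Thms.~6.2, 7.2, 8.16]{CHR}}]\label{thm:CHR}
Let $r\ge2$, let $\tri$ have a standard cusp at $T$, and let $\tri(\alpha)$ be obtained by replacing it with {\rm LST}$(\alpha)$. Let $\omega\in\hh_1(\bd M\setminus T;\Z)$ vanish on the cusp that meets the boundary of the standard cusp. If $\tri$ and $\tri(\alpha)$ are $1$-efficient, then
$\ind^\omega_{\tri(\alpha)}=\frac12\sum_\gamma\mathcal K_\alpha(\gamma)\,\ind_\tri^{(\gamma,\omega)}$.
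\end{thm}

Our results are as follows.

\begin{thm}[Main theorem]\label{thm:main}
Let $1\le s<r$ and let $\alpha_i$ be a slope on $T_i$ for $i\le s$. Suppose that one of the following holds.
\begin{enumerate}
\item[(a)] $M$ is hyperbolic, and each $\alpha_i$ avoids a certain finite set $B_i$, which depends only on $M$ and on the set of cusps being filled.
\item[(b)] $s=1$, and some triangulation of $M$ satisfies the hypotheses of Theorem~\ref{thm:CHR} for $\alpha_1$.
\end{enumerate}
Then $M(\alpha_1,\dots,\alpha_s)$ has a $1$-efficient triangulation. For every such triangulation $\tri'$, and every $1$-efficient triangulation $\tri$ of $M$,
\begin{equation}\label{eq:GY}
\ind^0_{\tri'}=\frac1{2^s}\sum_{\gamma_i\in\hh_1(T_i;\Z)}\ \prod_{i=1}^s\mathcal K_{\alpha_i}(\gamma_i)\;\ind_\tri^{(\gamma_1,\dots,\gamma_s,0,\dots,0)}.
\end{equation}
In case {\rm(a)}, only finitely many summands have degree below any given bound.
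\end{thm}

\begin{thm}[Invariance]\label{thm:inv}
If $\tri_1$ and $\tri_2$ are $1$-efficient ideal triangulations of $M$, then $\ind^\gamma_{\tri_1}=\ind^\gamma_{\tri_2}$ for all $\gamma=(\gamma_1,\dots,\gamma_r)\in\hh_1(\bd M;\Z)$. The common value is unchanged when any one $\gamma_i$ is replaced by $-\gamma_i$.
\end{thm}

The last assertion is the Weyl symmetry expected in physics~\cite{DGG,GY}.

The proofs take up the next four sections. Section~\ref{sec:networks} gives two local estimates, a degree bound and a stability statement. Section~\ref{sec:complex} constructs the invariant complex, and uses these estimates to control it. Section~\ref{sec:large} computes the resulting Euler characteristics, and Section~\ref{sec:proof} assembles the argument.

\section{Categorified spin networks}\label{sec:networks}

\subsection{Cobordisms and projectors}

We use Bar-Natan's dotted cobordisms~\cite[Sec.~11.2]{BN} over $\F=\Z/2$. A closed $1$-manifold $L$ with $|L|$ components has the space $\br L=V^{\otimes|L|}$, where $V=\F[x]/(x^2)$, $\deg1=-1$ and $\deg x=1$. Its elements are represented by dotted surfaces bounding $L$, of degree $-\chi+2\cdot\#\text{dots}$. We write $t^j$ for a degree shift and $[1]$ for a homological shift. If complexes of flat tangles are inserted in a diagram $L$, then $\br L$ is the total complex.

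For complexes of flat tangles in a disc with $2p$ endpoints, $\Hom(X,Y)=t^p\br{X^\vee\cup Y}$, where $X^\vee$ is the dual complex. A closed circle is isomorphic to $t\emptyset\oplus t^{-1}\emptyset$. A flat tangle without closed circles is a \emph{matching}. Between matchings, all homogeneous morphisms except the identities have positive degree.

For a complex $U$, let $\deg U$ be the infimum of the degrees in which it has homology. We say that $U$ is \emph{built from} complexes $U_j$ if it arises from them by homological shifts, cones, increasing unions and quasi-isomorphisms. Then $\deg U\ge\inf\deg U_j$.

Let $e_i$ be the Temperley-Lieb generator on strands $i,i+1$, and let $\sigma_i=\Cone(te_i\to1)$ be the complex of a crossing. The \emph{projector} $P_n$ is the union of the complexes $(\sigma_1\cdots\sigma_{n-1})^{nN}$ under the inclusions $1\to\sigma_i$. Its terms are $t^{|w|}w$, for words $w$ of length $|w|$ in the $e_i$. The empty word occurs once and gives a map $1\to P_n$. A \emph{turnback} is an arc joining two adjacent endpoints on the same side of a tangle or projector.

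We use the following theorem of Rozansky~\cite{Roz1}; see also~\cite{CK}. \emph{A closed diagram with projectors has finite-dimensional homology in each degree. Its Euler characteristic is its evaluation with Jones-Wenzl idempotents and loop value $t+t^{-1}$. It is acyclic if a turnback is attached to a projector.} In particular a projector \emph{absorbs} adjacent crossings and projectors on its strands: the maps $1\to\sigma_i$, $\sigma_i^{-1}\to1$ and $1\to P_m$ become quasi-isomorphisms next to it.

Inserting a letter $e_i$ in a flat diagram is a surgery, and creates at most one circle. Suppose that $L'$ arises from a closed flat diagram $L$ by inserting $\ell$ letters, of which $j$ form a forest on the set of circles of $L$. Performing these $j$ surgeries first shows that
\begin{equation}\label{eq:count}
\deg t^\ell\br{L'}\ge2j-|L|.
\end{equation}
Likewise, suppose a diagram in a disc has $m$ closed circles once its projectors are erased. Then it is built from matchings shifted by at least $-m$.

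Finally, put $P=P_n\otimes1$ and expand the middle factor of $PP_{n+1}P$. Only the matchings $1$ and $e_n$ survive, and a non-empty word has fewer closed circles than letters. Hence
\begin{equation}\label{eq:wenzl}
\Cone(P\to P_{n+1})\text{ is built from the complexes }t^jPe_nP,\quad j\ge1.
\end{equation}

\subsection{The tetrahedral network}

Let $k$ be an admissible weighting of a tetrahedron. Draw normal arcs with these weights on its boundary, and put a projector along each edge. Call the resulting complex $\Tet(k)$.

\begin{lem}\label{lem:tet}
With $a,b,z$ as in Section~\ref{ssec:weights}, $\deg\Tet(k)\ge ab-z$.
\end{lem}
\begin{proof}
We induct on the number of triangles. Suppose there are none, and $a\le b$. Two opposite edges have weight $a+b$, and one of their projectors absorbs the other four. Expand the second. A term $t^{|w|}w$ is acyclic unless it closes up the remaining projector without turnbacks. In that case the matching of $w$ has $a$ nested caps, $a$ nested cups, and $b-a$ through strands each displaced by $2a$ positions. Its arcs therefore cross the vertical lines between positions at least $2a^2+2a(b-a)=2ab$ times. Each letter accounts for two such crossings, and each closed circle for at least two. So $|w|$ exceeds the number of closed circles by at least $ab$. The closed projector has degree at least $-(a+b)=-z$ by~\eqref{eq:count}, which gives the bound.

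Now suppose there is a triangle at the vertex $0$. Let $k'$ and $k''$ be obtained by subtracting one and two such triangles. Apply~\eqref{eq:wenzl} on the three edges at $0$, separating the innermost loop around $0$. On each of these edges we get either $P$ or $t^jPeP$ with $j\ge1$.

Suppose some edge gets $P$. At that edge, move the vertex $0$ across the loop. Redraw the other two edges so that each runs along the nearest of its smaller projectors. The loop, the letters $e$ and all extra projectors now lie in one face. Expanding that face shows that the term is built from $t^j\Tet(k')$ with $j\ge-1$. Since $z(k')=z-1$, the bound follows.

Suppose all three edges get $PeP$. Draw each edge through the middle of its letter $e$, and insert a projector on the strands it crosses; this projector is absorbed. With their projectors erased, the three faces at $0$ contain at most one closed circle each. So the term is built from $t^j\Tet(k'')$ with $j\ge3-3=0$. If $k$ has at least two triangles at $0$, induction applies. Otherwise $k''$ violates a triangle inequality, in the face where the missing quad type would cut off $0$. Every matching in that face then has a turnback, and the term is acyclic.
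\end{proof}

\begin{cor}\label{cor:tet}
Let $L$ be a crossingless diagram on the boundary of a tetrahedron, with projectors $P_{k_e}$ along the edges. Suppose that at most $m$ other strands cross the edges, and at most $m$ circles lie inside faces. Then $\deg\br L\ge(a-C)_+(b-C)_+-z-C$, where $C$ depends only on $m$.
\end{cor}
\begin{proof}
By~\eqref{eq:wenzl}, $P_n\otimes1$ is built from $P_{n+1}$ and the $t^jPe_nP$, $j\ge1$. The latter absorb a copy of $P_{n-1}$ in the middle. Use this to merge the extra strands into the projectors one at a time. Each step changes one weight by $1$ and creates at most two circles in faces. Thus $\br L$ is built from $t^j\Tet(k')$ with $j\ge-3m$ and $|k'_e-k_e|\le m$. The numbers $\min(a,b)$, $\max(a,b)$ and $z$ are Lipschitz functions of the weights, so Lemma~\ref{lem:tet} gives the result.
\end{proof}

\subsection{Adding a loop}\label{ssec:loop}

Let a disc $O$ contain a matching. Create an undotted circle in $O$, and push it under the arcs by second Reidemeister moves until it runs along $\bd O$. Call the resulting chain map $u$. The Reidemeister map of~\cite{BN} is the sum of an identity and a saddle with a birth. It follows that
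\begin{equation}\label{eq:u}
u=\sum_\epsilon u_\epsilon,
\end{equation}
where $\epsilon$ runs over the coorientations of the arcs, and $u_\epsilon$ is the double curve sum of $(\text{arcs})\times[0,1]$ and $O\times\{\frac12\}$ resolved according to $\epsilon$. This surface consists of undotted discs, one for each region of $O$. In particular $u$ does not depend on where the circle was created.

Consider a diagram $L$ on a sphere with disjoint discs $O_1,\dots,O_h$, called \emph{holes}. Each hole is surrounded by a cycle of radially placed projectors. Between consecutive projectors around $O_v$ run $N_v$ parallel strands, which form the \emph{band} of $O_v$. Assume that, apart from the bands, $L$ has at most $C$ strands, crossings and projectors. Assume also that $O_1$ contains a matching, and that between $O_1$ and its band there are only disjoint arcs, each running from $\bd O_1$ to $\bd O_1$ or to an adjacent projector.

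Let $L^+$ be obtained by adding a loop along $\bd O_1$, under the strands it meets, and \emph{enlarging} each surrounding projector to include the loop. Enlarging means inserting $P_{n+1}$ next to $1\otimes P_n$. The map $u$ and the maps $1\to P_{n+1}$ give a map $\br L\to\br{L^+}$, homogeneous of bounded degree.

\begin{lem}\label{lem:loop}
The cone of this map has degree at least $N_1/3-\sum_vN_v-C'$, where $C'$ depends only on $C$.
\end{lem}
\begin{proof}
We let $C'$ increase during the proof. Put $j=\lfloor N_1/3\rfloor$, and call a map \emph{close} if its cone satisfies the stated bound. If two of $f$, $g$ and $gf$ are close, so is the third.

\emph{Step 1: counting circles.} Erase the projectors, and smooth the boundedly many crossings in any way. There are at most $\sum N_v+C'$ circles. Going once around $O_1$ shifts the positions in its band by a bounded amount. If the shift is zero, all but $C'$ of these positions lie on distinct circles. Otherwise the band meets at most $C'$ circles. In both cases~\eqref{eq:count} gives the following: a term with letters at $j-C'$ different positions in this band has degree at least $j-\sum N_v-C'$.

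\emph{Step 2: enlarging one projector.} Number the positions $0,1,\dots,n$ away from the hole, and let $P$ occupy $1,\dots,n$. Suppose $P$ is preceded by the product $\beta_y$ of $y\le C'$ crossings $\sigma_i$ that carries a strand from position $y$ to position $0$. Suppose $\beta_y$ is preceded by a projector $P'$ that contains the positions $y,\dots,y+2j$. We claim that enlarging $P$ is close.

Since $P'$ absorbs crossings, we may replace $\beta_y$ by $\beta_{y+j}$. We may also insert $P_{n+1}$ between $P'$ and $\beta_{y+j}$ rather than next to $P$, because either copy absorbs the braid and then the other copy. The cone is now built from the terms $t^{|w|}w$ of $P_{n+1}$ with $w$ non-empty.

Choose a maximal interval of consecutive indices that occur in $w$. Among the corresponding strands, $w$ has a turnback on each side. The one facing $\beta_{y+j}$ slides through the braid onto $P$, unless it involves position $y+j$. The one facing $P'$ is attached to $P'$ if it lies within $y,\dots,y+2j$. So the term is acyclic unless $w$ contains all of $e_y,\dots,e_{y+j-1}$ or all of $e_{y+j},\dots,e_{y+2j-1}$. Expand the braid and the other projectors. Step 1 proves the claim.

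\emph{Step 3: going around the hole.} The loop passes under the arcs that enter a projector on one side, and under those that enter it on the other. These crossings are of type $\sigma$ on one side and $\sigma^{-1}$ on the other. Travel around $O_1$ in the direction for which the type $\sigma$ comes first.

Double the first projector. Between the two copies, insert a crossing $\sigma_0$ of the loop with the next strand. The birth of an undotted circle followed by $1\to\sigma_0$ is the homotopy equivalence of the first Reidemeister move. So $u$ followed by this insertion is a homotopy equivalence. In $L^+$ the new crossing is absorbed. It therefore suffices to show that enlarging the projectors is close when this crossing is present.

Step 2 with $y=1$ applies to the first projector. Suppose a projector $P'$ has been enlarged, and consider the sector that follows it. The crossings of the loop with arcs that end on $P'$ are absorbed by $P'$. Its crossings with arcs that return to $O_1$ cancel by second Reidemeister moves. The remaining crossings form a braid $\beta_y$, so Step 2 applies to the next projector. Continuing around the hole completes the proof.
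\end{proof}

\section{A chain complex for the 3D index}\label{sec:complex}

In this section $\tri$ is any ideal triangulation. Truncate its tetrahedra, so that each face is a hexagon with three long sides on edges and three short sides on $\bd M$. Let $\xi\subset\bd M$ be an unoriented multicurve transverse to the short sides. It need not be normal.

\subsection{Definition}

Mark $k_e\ge0$ points on each edge $e$. Together with $\xi$ they mark points on the boundary of each face $f$, say $2p_f$ of them. Let $\cC_f$ be the dg category of bounded complexes of shifted flat tangles in $f$ with these endpoints; it is zero if their number is odd. Coorient the faces, so that an object $X$ appears as $X$ on one side and as $X^\vee$ on the other. Objects on the four faces of $\Delta$, together with $\xi\cap\Delta$, form a closed diagram. Let $W_\Delta$ be its complex. Then $\bigotimes W_\Delta$ is a bimodule over $\bigotimes\cC_f$, and we let $H(k)$ be its Hochschild complex, shifted by $t^{\sum p_f}$.

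Thus $H(k)$ is the normalised total complex of a simplicial object. An $l$-simplex consists of a chain of $l$ morphisms in each face, and an element of each $W_\Delta$ for the objects at the ends of these chains. In simplicial degree zero this is a dotted surface in the complement of the edges.

Next we attach the edges. The faces cut the annulus $A_e$ around an edge $e$ into squares, and cut $A_e\times[0,1]$ into cubes. Given multicurves $Y,Y'$ at its two ends, make the same construction for these cubes, using flat tangles rather than complexes on the cuts. This gives a complex $\cA'_e(Y,Y')$. Stacking, performed in each simplicial degree and combined with the shuffle product, makes $\cA'_e$ a dg category. It is a model for the category of the annulus in~\cite{HRW}. To make stacking strictly associative, we record each tangle together with its decomposition into stacked pieces; morphisms ignore this decomposition.

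Let $\cA_e$ be the full subcategory on the objects $n\ge0$, where $n$ consists of $n$ parallel essential circles. Stacking makes $H$ a module over $\bigotimes\cA_e$. It extends to $\bigotimes\cA'_e$, by inserting the tangle in each square along the corresponding edge of a tetrahedron. Gluing surfaces makes $D_e(Y)=\br Y$ a module on the other side, on which positive simplicial degrees act by zero.

\begin{defn}
We put $\cS(\tri,\xi)=H\otimes^{\mathbf L}_{\bigotimes\cA_e}\bigotimes_eD_e$, computed with one normalised bar construction for each edge.
\end{defn}

The same definition applies to a decomposition into other polyhedra.

\begin{lem}\label{lem:annulus}
An object of $\cA'_e$ with $n$ essential circles is homotopy equivalent to a sum of shifts of the object $n$.
\end{lem}
\begin{proof}
In zeroth homology a cobordism may be moved across a cut. The trace of an isotopy is therefore invertible there, with inverse the trace of the reverse isotopy. An inessential circle can be isotoped into one square and replaced by $t\emptyset\oplus t^{-1}\emptyset$.
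\end{proof}

\subsection{Adding a torus}

For each cusp $T_i$ we define a chain map $\tau_i$ of $\cS(\tri,\xi)$, which adds a torus parallel to $T_i$ passing under $\xi$.
\begin{itemize}
\item At each end of an edge on $T_i$, add a marked point. Add an identity strand and sheet to the morphisms of $\cA_e$, and an undotted disc to $D_e$.
\item Along each short side on $T_i$, attach to the objects of $\cC_f$ an arc passing under the strands that end on that side. Extend morphisms by the identity. We interpret the crossings using the boundary orientation of the tetrahedron in which $X$ appears undualised.
\item In each tetrahedron the new arcs form a loop around each truncation triangle on $T_i$. Dualising a crossing has the same effect as reversing the orientation, so this loop passes under all strands. Apply the map $u$ of Section~\ref{ssec:loop} to $W_\Delta$.
\end{itemize}
These operations commute with composition and stacking, which take place elsewhere. So $\tau_i$ is a chain map, and the $\tau_i$ commute with each other. In each $u_\epsilon$ every arc has one smoothing of each kind, so the shifts of the crossings cancel against those of their duals. Since $\chi(T_i)=0$, the map $\tau_i$ preserves both gradings. Hence $\cS(\tri,\xi)$ is a complex of graded modules over
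\[
R=\F[\tau_1,\dots,\tau_r].
\]

\begin{prop}\label{prop:pachner}
A $2$-$3$ move does not change the homology of $\cS(\tri,\xi)$ as a bigraded $R$-module.
\end{prop}
\begin{proof}
Let $\mathcal P$ be the decomposition in which the two, or three, tetrahedra are merged into a bipyramid. Both complexes map to $\cS(\mathcal P,\xi)$, by composing the morphisms in the interior faces and gluing the surfaces. On the side with three tetrahedra we also glue in $D_e$ for the interior edge $e$, and send positive bar degrees for $e$ to zero. These maps commute with the $\tau_i$ by~\eqref{eq:u}. Indeed, gluing pairs equal smoothings on the two sides of a face, and the double curve sums then fit together to give the double curve sums for the larger truncation polygon.

We show that both maps are quasi-isomorphisms. By the Eilenberg-Zilber theorem we may fix the objects on the other faces, and by taking cones we may assume that they are flat.

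As a function of the object on one face, the complex of a ball is representable. By the Yoneda lemma, deleting a face between two distinct balls is therefore a quasi-isomorphism. This applies to the two tetrahedra. It also applies, on both sides of the move, to the cubes that are merged in the categories $\cA_{e'}$ of the outer edges $e'$.

The three tetrahedra and their three interior faces contribute $\cA'_e(Y,n)$. Here $Y$ is the diagram on the boundary of the bipyramid, with small discs around the ends of $e$ removed. Allowing complexes on the interior faces makes no difference, by Morita invariance. It remains to see that $\cA'_e(Y,-)\otimes^{\mathbf L}_{\cA_e}D_e\to\br Y$ is a quasi-isomorphism. For $Y$ in $\cA_e$ this is the Yoneda lemma, and Lemma~\ref{lem:annulus} gives the general case.
\end{proof}

\subsection{The weight filtration}

A word in the bar construction involves a sequence of objects of $\cA_e$ for each edge $e$. Let $k_e$ be the largest of them. The differential does not increase any $k_e$. Let $G_k$ be the subquotient spanned by the words with a given $k$, so that $\tau_i$ maps $G_k$ to $G_{k+\nu_i}$.

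The complement of the edges is a handlebody. In its double, consider the link formed by $\xi$ and the meridians of the edges, the latter coloured by the $k_e$, with the surface framing. Let $Z(k,\xi)$ be its Kauffman bracket multiplied by $\prod_e[k_e+1]$. Call a matching in a face \emph{reduced} if it has no turnback on a long side. By the usual rule for cutting along spheres, the bracket is obtained by contracting the evaluations of the tetrahedra with the inverse Gram matrices of the reduced matchings. All these evaluations have Jones-Wenzl idempotents on the edges.

\begin{prop}\label{prop:graded}
Fix a degree $d$.
\begin{enumerate}
\item $G_k$ has finite-dimensional homology in each degree, and Euler characteristic $Z(k,\xi)$.
\item If $\tri$ is $1$-efficient, the $k$ with $\deg G_k\le d$ lie in finitely many cosets of $\Lambda$.
\item For each coset $\{k=k^0+\sum N_i\nu_i\}$ there is $N_0$ with the following properties. The complex $G_k$ is acyclic if some $N_i<-N_0$. The map $\tau_i\colon G_k\to G_{k+\nu_i}$ is a quasi-isomorphism in degrees at most $d$ whenever $N_i\ge N_0$.
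\end{enumerate}
\end{prop}
\begin{proof}
\emph{Step 1: cutting words.} Let the objects of a dg category $\cC$ be divided into classes $\cN$ and $\cR$. For a module $U$ put
\[
\overline U(X)=\Cone\big(U\otimes^{\mathbf L}_{\cN}\cC(-,X)\to U(X)\big),
\]
and do likewise for modules on the other side. Write $\overline\cC(X',X)$ for the case $U=\cC(X',-)$, and $\overline\cC_+$ for its quotient by the identities. Filter the bar complex of $U\otimes^{\mathbf L}_\cC U'$ by the number of occurrences of objects of $\cR$. Cutting the words at these occurrences identifies the layer with $l+1$ occurrences with
\begin{equation}\label{eq:layers}
\bigoplus_{X_0,\dots,X_l\in\cR}\overline U(X_0)\otimes\overline\cC_+(X_0,X_1)[1]\otimes\dots\otimes\overline\cC_+(X_{l-1},X_l)[1]\otimes\overline{U'}(X_l).
\end{equation}
The same holds for a Hochschild complex, with a bimodule in place of the two outer factors.

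Suppose that projectors can be attached to $X$, giving $XP$, with two properties. Every term of $XP$ other than $X$ is equivalent to a sum of shifted objects of $\cN$, and $\cC(Y,XP)$ is acyclic for $Y\in\cN$. Since $\overline U$ is acyclic on $\cN$, we then have quasi-isomorphisms
\begin{equation}\label{eq:localise}
\overline U(X)\longrightarrow\overline U(XP)\longleftarrow U(XP).
\end{equation}

\emph{Step 2: edges.} For each edge take $\cN=\{0,\dots,k_e-1\}$ and $\cR=\{k_e\}$, and attach a projector in every square. The first property holds by Lemma~\ref{lem:annulus}. The second holds because a tangle from fewer points to $k_e$ points has a turnback. Reflection identifies $\cA'_e$ with its opposite, so this applies on both sides. Thus $G_k$ is filtered with layers
\[
\overline H\otimes\bigotimes_e\Big((\overline\cA_{e,+}[1])^{\otimes l_e}\otimes\overline D_e\Big),\qquad l_e\ge0.
\]
Here $\overline D_e$ is a closed projector, with Euler characteristic $[k_e+1]$ and degree at least $-k_e$. The complex $\overline H$ is $H(k)$ with each $W_\Delta$ replaced by $\overline W_\Delta$, which has projectors on all six edges. Similarly $\overline\cA_e$ has a projector in each cube.

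\emph{Step 3: faces.} For each face let $\cR$ be the finite set of reduced matchings. Let $\cN$ consist of the complexes all of whose terms have a turnback on a long side. Together these generate $\cC_f$, so they suffice to compute the Hochschild complex. Each $\overline W_\Delta$ is acyclic when one of its arguments lies in $\cN$. So the layers of $\overline H$ are products of the $\overline W_\Delta$, evaluated on reduced matchings, with factors $\overline\cC_{f,+}[1]$.

These factors have positive degree, since they can be computed using only the matchings in $\cN$. By~\eqref{eq:localise}, the matrix of Euler characteristics of $\overline\cC_f$ is $g=t^{p_f}\cdot(\text{Gram matrix})$. Each face therefore contributes $t^{p_f}\sum_l(1-g)^l$, which is the inverse Gram matrix.

Apply the same argument to $\overline\cA_e$. Each cut has a single reduced matching. If there are $m$ cubes, the layers are $E^{\otimes m}\otimes(E_+[1])^{\otimes l}$, where $E=\Hom(1,P_{k_e})$. So $\overline\cA_{e,+}$ has positive degree, and $\chi(\overline\cA_e)=\chi(E)^m\chi(E)^{-m}=1$. In each degree only finitely many layers of $G_k$ have homology, and (1) follows.

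\emph{Step 4: the degree bound.} Extend the edges of $\Delta$ to the centres of its truncation triangles, and apply Corollary~\ref{cor:tet} to $\overline W_\Delta$. Using~\eqref{eq:z} we get
\[
\deg G_k\ge\sum_fp_f-|k|+\sum_\Delta\min\deg\overline W_\Delta\ge-\chi(S_k)+\sum_\Delta(a_\Delta-C)_+(b_\Delta-C)_+-C,
\]
where $C$ depends only on $\tri$ and $\xi$. If $G_k\ne0$, then $\xi$ determines the parities of the face sums of $k$. Now (2) follows from Section~\ref{ssec:weights} and Lemma~\ref{lem:growth} with $J=\emptyset$.

\emph{Step 5: stability.} Fix a coset. At a corner on $T_i$, a reduced matching has $N_i+O(1)$ parallel arcs between the two long sides. If $N_i$ is very negative there are no reduced matchings, and $G_k$ is acyclic.

If $N_i$ is large, adding one more parallel arc at each corner on $T_i$ is a bijection $X\mapsto X^+$ between reduced matchings. Modulo $\cN$, the complex $\tau_iX$ is equivalent to a shift of $X^+$. To see this, cancel its crossings with arcs that return to the short side. Each remaining crossing is, in turn, adjacent to a long side, where one of its smoothings gives a turnback. So in Step 3 for $G_{k+\nu_i}$ we may use the objects $\tau_iX$ as the class $\cR$. We also use the enlarged projectors of Section~\ref{ssec:loop} there. Then $\tau_i$ preserves all the filtrations and commutes with~\eqref{eq:localise}.

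On each factor $\overline W_\Delta$, $\overline\cC_f$, $E$ or $\overline D_e$, the map $\tau_i$ is now a composite of maps as in Lemma~\ref{lem:loop}. The holes are the truncation triangles, the doubled short sides and the ends of the edges. A hole on $T_j$ has a band of $N_j+O(1)$ strands. The factors $\overline\cC_f$ and $E$ already contain the shift by $\sum N_v$ over their holes, up to a constant. Since $\chi(T_j)=0$ for every $j$, the shift $t^{\sum p_f}$ supplies it for the $\overline W_\Delta$ and $\overline D_e$.

With these shifts, all factors have degree bounded below, and the repeated factors have positive degree. On each factor, $\tau_i$ is the identity or has a cone of degree at least $N_i/3-C$, with $C$ independent of all the $N_j$. The same bound, with a larger $C$, follows for every layer and hence for $G_k$. This proves (3).
\end{proof}

\section{Large colourings}\label{sec:large}

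We now let $\tri$ be $1$-efficient and compute the limits of $Z(k,\xi)$. For empty $\xi$ this is the computation of~\cite{FKB,GV}.

\subsection{The shadow formula}

Let $\Sigma$ be the spine dual to $\tri$. Project $\xi$ to $\Sigma$ in general position, and attach the annuli $\xi\times[0,1]$ swept out by the projection. The result is a simple polyhedron. Besides the vertices of $\Sigma$ it has \emph{new vertices}, where $\xi$ crosses an edge of $\Sigma$ or crosses itself.

A \emph{state} $n$ is an admissible colouring of its regions in which the annuli have colour $1$. The colour then jumps by $\pm1$ across each segment of $\xi$. Let $k(n)_e$ be the colour at the \emph{base point} $e\cap\Sigma$. Turaev's shadow formula~\cite{Tur,CM}, with all gleams zero, gives
\[
Z(k,\xi)=\sum_{k(n)=k}w(n),\qquad w(n)=\prod_{\text{regions }\rho\subset\Sigma}[n_\rho+1]\ \prod_{\text{vertices}}\mathrm{tet}\ \prod_{\text{edges}}\theta^{-1},
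\]
where $\mathrm{tet}$ and $\theta$ are the evaluations of the tetrahedral and theta networks. The standard formula for the first (see~\cite[Sec.~3]{CM}) can be written as
\begin{equation}\label{eq:tet}
\mathrm{tet}=\frac{\prod_{12}(q)_{\text{corner}}}{(1-q)\prod_6(q)_{\text{colour}}}\sum\frac{t^{-z}\,q^{\delta(a,b,c)/2}\,(q)_{z+1}}{(q)_a(q)_b(q)_c\prod_{i=0}^3(q)_{x_i}}.
\end{equation}
The twelve corner numbers count the normal arcs. The sum is over all ways of realising the colours by $x_0,\dots,x_3$ triangles and $a,b,c$ quads, and $z$ is the total number of discs. Setting one colour to zero gives $\theta$.

Adding $\nu_i$ to $k(n)$ while keeping the jumps divides the states into \emph{families}. Each family is parametrised by integers $N_1,\dots,N_r$ that are bounded below. A state is \emph{coherent} if its jumps agree on the two sides of every new vertex. They then define a coorientation $\epsilon$ of $\xi$. This determines an orientation, and hence a class $[\xi,\epsilon]\in\hh_1(\bd M;\Z)$; the sign convention is fixed in the proof below.

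\begin{lem}\label{lem:limit}
Fix a degree $d$.
\begin{enumerate}
\item The coefficient of $t^d$ in $w(n)$ is bounded, and vanishes outside finitely many families.
\item In an incoherent family, $w(n)\to0$ as all $N_i\to\infty$. If the family is incoherent at a crossing of strands from $T_i$ and $T_j$, the coefficient vanishes unless $N_i$ and $N_j$ are bounded.
\item For each $\epsilon$, the coherent families correspond bijectively to the integer solutions $S$ modulo $\T$ with $\bd S=[\xi,\epsilon]$, and $w(n)\to I(S)$ as all $N_i\to\infty$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $a_v,b_v,y_v$ be the numbers of Section~\ref{ssec:weights} at a vertex $v$. By~\eqref{eq:z} and~\eqref{eq:tet},
\[
\deg w(n)=-\chi_n+\sum_va_vb_v,\qquad\chi_n=\sum_{\rho\subset\Sigma}n_\rho-\sum_vy_v.
\]
At a new vertex, $y_v$ is the average of the four colours beside $\xi$, up to a bounded error. The error is zero if the state is coherent there. These averages cancel the extra regions created by $\xi$, up to a bounded error, so $\chi_n=\chi(S_{k(n)})+O(1)$. Lemma~\ref{lem:growth} now gives the finiteness in (1). Boundedness holds because each term involves a bounded number of factors $(q)_m^{\pm1}$.

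At an incoherent vertex there is one quad of one type and many of another. The second number is $N_i+O(1)$ on an edge of $\Sigma$, and $N_i+N_j+O(1)$ at a crossing. This proves (2).

For a coherent state, let $S$ consist of the quad coordinates at the vertices of $\Sigma$. A coherent family can be carried along an isotopy of $\xi$ in $\bd M$. Passing a vertex of $\Sigma$ adds or removes a triangle, so $S$ does not change. When $\xi$ is normal, place it so that each normal arc cuts off the corresponding corner of a region of $\Sigma$. Then
\[
S\equiv-\tfrac12\sum k(n)_eE_e\pm\tfrac12\Gamma_\xi
\]
modulo real tetrahedral solutions. We choose the convention for orientations that makes the sign positive. Thus $\bd S=[\xi,\epsilon]$.

Conversely, every integer solution with this boundary has this form for some $k\in\Z^\E$. Integrality says that the four face sums at each vertex of $\Sigma$ have equal parity. The parity is constant along the edges of $\Sigma$. After adding $1$ to every $k_e$ if necessary, it is even, and we obtain states for all large $N_i$. The family is unique by Section~\ref{ssec:weights}.

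We next compute the limit, omitting the factors $t^{-z}/(1-q)$. By~\eqref{eq:J} and~\eqref{eq:tet}, a vertex of $\Sigma$ tends to $(q)_\infty^2\jtet(S|_\Delta)$. A theta on an edge of $\Sigma$ tends to $(q)_\infty$, and so does a coherent new vertex on such an edge. Regions, segments of $\xi$ and coherent crossings tend to $1$. The powers of $(q)_\infty$ cancel because $\Sigma$ has twice as many edges as vertices. The powers of $1-q$ cancel because $\chi(\Sigma)=0$. Hence $w(n)\to t^{-\chi_n}\prod\jtet(S|_\Delta)$.

It remains to prove that $\chi_n=\chi(S)$. Extend $-\chi$ to a linear form $\sum_Q\vartheta_QS_Q$ in the quad coordinates. The $\vartheta_Q$ sum to $1$ in each tetrahedron and to $2$ around each edge. Give each corner of a region of $\Sigma$ the weight $\vartheta_Q$ of the quad that faces it, and give the four corners beside $\xi$ at a new vertex the weight $\frac12$. Let $\kappa(\rho)$ be $1$ minus half the total weight of the corners of $\rho$. Then
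\[
\chi_n-\chi(S)=\sum_\rho n_\rho\,\kappa(\rho).
\]
The function $\kappa$ is additive under subdivision, and vanishes on each original region of $\Sigma$. So the right-hand side is the sum, over the arcs in which $\xi$ crosses these regions, of $\kappa$ of the positive side of the arc. Pushing $\xi$ across an edge of $\Sigma$ changes this sum by $\frac12-\frac12=0$. Pushing it across a vertex changes it by $\pm\frac12(1-\sum\vartheta_Q)=0$. For normal $\xi$, placed as above, the arcs cut off corners alternately on their positive and negative sides. The sum is then $\pm\frac12\chi(\Gamma_\xi)=0$.
\end{proof}

Adding over all families, we obtain
\begin{equation}\label{eq:limit}
\sum_{k\in\Z^\E/\Lambda}\ \lim_{N_1,\dots,N_r\to\infty}Z\Big(k+\sum N_i\nu_i,\ \xi\Big)=\sum_\epsilon\ind_\tri^{[\xi,\epsilon]}.
\end{equation}

\subsection{Reversing a boundary curve}

To separate the terms of~\eqref{eq:limit} we need the following symmetry.

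\begin{prop}\label{prop:weyl}
$\ind_\tri^\gamma$ is unchanged when one $\gamma_i$ is replaced by $-\gamma_i$.
\end{prop}
\begin{proof}
Write $\gamma_i=m_i\beta_i$, with $\beta_i$ primitive and $m_i\ge0$. Let $\xi$ consist of $m_i$ copies of $\beta_i$ on each $T_i$. Fix $d$, and for $0<\lambda<1$ put
\[
\zeta(\xi)=\sum_k\lambda^{|k|}\,[t^d]Z(k,\xi),
\]
where $[t^d]$ takes a coefficient. This converges by Lemma~\ref{lem:limit}. It depends only on the isotopy class of $\xi$ in the complement of the ends of the edges.

Let $J$ be a non-empty set of indices with $m_i>0$. For each $i\in J$, translate $\xi\cap T_i$ once around $T_i$. Each component passes each end of an edge on $T_i$ once, always in the same direction. We may assume that these passages happen one at a time. Choose one passage for each $i\in J$, and form the mixed difference of $\zeta$ over the $2^{|J|}$ positions just before and after them. Since the curves return to their initial positions, the sum of these differences over all choices is zero.

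To compute one difference, use the position of $\xi$ at the moment of passage. Its projection runs through the relevant base points. If both ends of an edge are involved, we arrange that the two strands cross transversely at its base point. The $2^{|J|}$ state sums then have the same states and weights, and differ only in the sides on which $k(n)$ is read. A state that is coherent at these crossings contributes
\[
\lambda^{|k(n)|}\prod_{i\in J}(\lambda^{\eta_i}-1)\ [t^d]w(n),
\]
where $\eta_i=\pm1$ is the jump across the $i$-th strand.

Multiply by $(1-\lambda)^{r-|J|}$ and let $\lambda\to1$. Consider a family that is incoherent at $p\ge1$ of these crossings. Its difference factor is $O((1-\lambda)^{|J|-p})$, and $2p$ of its parameters are bounded by Lemma~\ref{lem:limit}(2). So it contributes $O((1-\lambda)^p)$. By Lemma~\ref{lem:limit} and Abel's theorem, the other families give
\[
\pm\prod_{j=1}^r|\nu_j|^{-1}\sum_\epsilon\prod_{i\in J}\eta_i(\epsilon)\ [t^d]\ind_\tri^{[\xi,\epsilon]},
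\]
with a sign that does not depend on the passages.

Write $[\xi,\epsilon]=\sum\mu_i(\epsilon)\beta_i$. Summing over all choices of passages gives
\[
\sum_\epsilon\prod_{i\in J}\mu_i(\epsilon)\ \ind_\tri^{[\xi,\epsilon]}=0.
\]
We induct on $\sum m_i$. The terms in which some $|\mu_i|<m_i$ cancel in pairs, by the inductive hypothesis. What remains says that the function $(\pm,\dots,\pm)\mapsto\ind_\tri^{(\pm\gamma_1,\dots,\pm\gamma_r)}$ is orthogonal to every non-trivial character of the group of signs. It is therefore constant.
\end{proof}

\section{Proof of the main result}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:inv}]
Let $\tri$ be $1$-efficient, and let $\cS^d$ be the part of $\cS(\tri,\xi)$ of degree $d$. Let $F_n\subset\cS^d$ be spanned by the words with $|k|\le n$. By Proposition~\ref{prop:graded}, the total homology of the associated graded complex $\bigoplus_kG_k^d$ is finitely generated over $R$. The rank of the summand belonging to a coset of $\Lambda$ is its stable dimension as all $N_i\to\infty$. So the alternating sum of the ranks is the coefficient of $t^d$ in~\eqref{eq:limit}.

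Form the Rees complex $\mathcal F=\bigoplus_nF_nh^n$ over $R[h]$, where $\tau_i$ acts as $\tau_ih^{|\nu_i|}$. Then $\mathcal F/h\mathcal F$ is the associated graded complex, and $\mathcal F/(h-1)\mathcal F=\cS^d$. The module $\hh_*(\mathcal F)/h\hh_*(\mathcal F)$ embeds in $\hh_*(\mathcal F/h\mathcal F)$. So $\hh_*(\mathcal F)$ is finitely generated, by the graded Nakayama lemma. Tensor with the fraction field of $R$. We obtain a torsion-free complex with finitely generated homology over a polynomial ring in the single variable $h$. Its specialisations at $h=0$ and $h=1$ have the same Euler characteristic. Hence
\begin{equation}\label{eq:euler}
\sum_j(-1)^j\operatorname{rank}_R\hh_j(\cS^d)=[t^d]\sum_\epsilon\ind_\tri^{[\xi,\epsilon]}.
\end{equation}

Any two ideal triangulations of $M$ with at least two tetrahedra are related, up to isotopy, by $2$-$3$ moves and their inverses~\cite{Mat,Ame}. An orientable manifold with torus boundary has no ideal triangulation with one tetrahedron. Choose such a sequence from $\tri_1$ to an isotopic copy of $\tri_2$, in general position with respect to $\xi$. By Proposition~\ref{prop:pachner}, the left-hand side of~\eqref{eq:euler} is the same at its two ends. Therefore
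\[
\sum_\epsilon\ind_{\tri_1}^{[\xi,\epsilon]}=\sum_\epsilon\ind_{\tri_2}^{[\xi,\epsilon]}
\]
for every $\xi$. Let $\xi$ represent $\gamma$ with the least number of components. By Proposition~\ref{prop:weyl}, each side is a fixed power of $2$ times $\ind^\gamma$, plus indices of classes with fewer components. Induction on the number of components completes the proof.
\end{proof}

\begin{proof}[Proof of the Main Theorem~\ref{thm:main}]
By Theorem~\ref{thm:inv}, applied to $M$ and to the filled manifold, it suffices to prove~\eqref{eq:GY} for one pair of $1$-efficient triangulations. In case (b), Theorem~\ref{thm:CHR} provides such a pair.

In case (a), take $\tri^*$ and the sets $B_i$ from Theorem~\ref{thm:efficient}. Fix norms on the spaces $\hh_1(T_i;\mathbb R)$. The map $\bd$ is linear, so Lemma~\ref{lem:growth} gives $\varepsilon>0$ and $C$ with
\[
\deg\ind_{\tri^*}^{(\gamma_1,\dots,\gamma_s,0,\dots,0)}\ge\varepsilon\sum\|\gamma_i\|-C.
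\]
Add to $B_i$ the finitely many slopes of norm less than $2/\varepsilon$. Since $\deg\mathcal K_{\alpha_i}(\gamma_i)\ge-\|\gamma_i\|/\|\alpha_i\|$, each summand of~\eqref{eq:GY} has degree at least $\frac\varepsilon2\sum\|\gamma_i\|-C$. This proves the convergence statement, and allows us to sum in any order.

Replace the standard cusps of $\tri^*$ by layered solid tori one at a time. By Theorem~\ref{thm:efficient}, every intermediate triangulation is $1$-efficient. The boundaries of the standard cusps meet only $T_{s+1},\dots,T_r$, where the boundary class is zero. So Theorem~\ref{thm:CHR} applies at each of the $s$ steps, and composing the resulting identities gives~\eqref{eq:GY}.
\end{proof}

\section{Open questions}\label{sec:questions}

\begin{enumerate}
\item By Theorem~\ref{thm:inv}, the Gang-Yonekura series of a one-cusped manifold $M$ and a slope $\alpha$ depends only on $(M,\alpha)$. We have not shown that it depends only on the closed manifold $M(\alpha)$, as asked in~\cite[Sec.~15]{CHR}. Does this follow from an extension of $\cS$ over $3$-handles?
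\item Does~\eqref{eq:GY} hold for the slopes excluded in Theorem~\ref{thm:main}, whenever both sides converge?
\item Are the $1$-efficient triangulations of $M$ connected by $2$-$3$ and $0$-$2$ moves and their inverses? Our argument does not decide this.
\item The individual ranks in~\eqref{eq:euler} refine the index. What do they count?
\end{enumerate}

\begin{thebibliography}{GHHR16}

\bibitem[AF07]{AF} M.~Asaeda and C.~Frohman. A note on the Bar-Natan skein module. \emph{Internat. J. Math.}, 18, 2007.

\bibitem[Ame05]{Ame} G.~Amendola. A calculus for ideal triangulations of three-manifolds with embedded arcs. \emph{Math. Nachr.}, 278, 2005.

\bibitem[BN05]{BN} D.~Bar-Natan. Khovanov's homology for tangles and cobordisms. \emph{Geom. Topol.}, 9, 2005.

\bibitem[BS07]{BS} A.~Bobenko and B.~Springborn. A discrete Laplace-Beltrami operator for simplicial surfaces. \emph{Discrete Comput. Geom.}, 38, 2007.

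\bibitem[CHR25]{CHR} D.~Celoria, C.~D. Hodgson and J.~H. Rubinstein. The 3D index and Dehn filling. arXiv:2509.09886, 2025.

\bibitem[CK12]{CK} B.~Cooper and V.~Krushkal. Categorification of the Jones-Wenzl projectors. \emph{Quantum Topol.}, 3, 2012.

\bibitem[CM17]{CM} A.~Carrega and B.~Martelli. Shadows, ribbon surfaces, and quantum invariants. \emph{Quantum Topol.}, 8, 2017.

\bibitem[DGG13]{DGG} T.~Dimofte, D.~Gaiotto and S.~Gukov. 3-manifolds and 3d indices. \emph{Adv. Theor. Math. Phys.}, 17, 2013.

\bibitem[EP88]{EP} D.~B.~A. Epstein and R.~C. Penner. Euclidean decompositions of noncompact hyperbolic manifolds. \emph{J. Differential Geom.}, 27, 1988.

\bibitem[FG09]{FG} D.~Futer and F.~Gu\'eritaud. Angled decompositions of arborescent link complements. \emph{Proc. Lond. Math. Soc.}, 98, 2009.

\bibitem[FKB08]{FKB} C.~Frohman and J.~Kania-Bartoszynska. The quantum content of the normal surfaces in a three-manifold. \emph{J. Knot Theory Ramifications}, 17, 2008.

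\bibitem[Ge26]{Ge} H.~Ge. Geometric ideal triangulations of hyperbolic 3-manifolds. arXiv:2609.27635, 2026.

\bibitem[GHHR16]{GHHR} S.~Garoufalidis, C.~D. Hodgson, N.~R. Hoffman and J.~H. Rubinstein. The 3D-index and normal surfaces. \emph{Illinois J. Math.}, 60, 2016.

\bibitem[GHRS15]{GHRS} S.~Garoufalidis, C.~D. Hodgson, J.~H. Rubinstein and H.~Segerman. 1-efficient triangulations and the index of a cusped hyperbolic 3-manifold. \emph{Geom. Topol.}, 19, 2015.

\bibitem[GK19]{GK} S.~Garoufalidis and R.~Kashaev. A meromorphic extension of the 3D index. \emph{Res. Math. Sci.}, 6, 2019.

\bibitem[GS10]{GS} F.~Gu\'eritaud and S.~Schleimer. Canonical triangulations of Dehn fillings. \emph{Geom. Topol.}, 14, 2010.

\bibitem[GvdV23]{GV} S.~Garoufalidis and R.~van der Veen. The FKB invariant is the 3d index. \emph{Quantum Topol.}, 13:525--538, 2023.

\bibitem[GY18]{GY} D.~Gang and K.~Yonekura. Symmetry enhancement and closing of knots in 3d/3d correspondence. \emph{J. High Energy Phys.}, 2018(7):145.

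\bibitem[HRW24]{HRW} M.~Hogancamp, D.~E.~V. Rose and P.~Wedrich. Bordered invariants from Khovanov homology. arXiv:2404.06301, 2024.

\bibitem[KSS24]{KSS} T.~Kalelkar, S.~Schleimer and H.~Segerman. Connecting essential triangulations I: via 2-3 and 0-2 moves. arXiv:2405.03539, 2024.

\bibitem[Mat07]{Mat} S.~Matveev. \emph{Algorithmic topology and classification of 3-manifolds}. Springer, second edition, 2007.

\bibitem[MW12]{MW} S.~Morrison and K.~Walker. Blob homology. \emph{Geom. Topol.}, 16, 2012.

\bibitem[Riv96]{Riv} I.~Rivin. A characterization of ideal polyhedra in hyperbolic 3-space. \emph{Ann. of Math.}, 143, 1996.

\bibitem[Roz14a]{Roz1} L.~Rozansky. An infinite torus braid yields a categorified Jones-Wenzl projector. \emph{Fund. Math.}, 225, 2014.

\bibitem[Roz14b]{Roz2} L.~Rozansky. Khovanov homology of a unicolored B-adequate link has a tail. \emph{Quantum Topol.}, 5, 2014.

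\bibitem[Tur94]{Tur} V.~Turaev. \emph{Quantum invariants of knots and 3-manifolds}. de Gruyter, 1994.

\end{thebibliography}
\end{document}
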